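\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\title{Energy decay for waves in the Bunimovich stadium\\ damped near a single point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\real}{{\bf R}}
\newcommand{\nn}{{\bf n}}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\VV}{{\cal V}}
\newcommand{\dz}{\,d_hz}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{{\rm Lip}\,}
\renewcommand{\Re}{{\rm Re}\,}
\numberwithin{equation}{section}

\newtheorem{dref}{Definition}[section]
\newtheorem{lemma}[dref]{Lemma}
\newtheorem{theo}[dref]{Theorem}
\newtheorem{prop}[dref]{Proposition}
\newenvironment{proof}{\vspace{.3cm}\noindent{{\em Proof:}}}{\hfill$\Box$\vspace{.3cm}}

\begin{document}
\maketitle

\begin{abstract}
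We prove that the energy of smooth damped waves in the Bunimovich stadium decays polynomially as soon as the damping is positive near one point of a flat side. No condition is placed on the chaotic set of undamped trajectories. The result follows from a control estimate for the Helmholtz equation, which also gives lower bounds for the mass of every Dirichlet eigenfunction in arbitrarily small sets.
\end{abstract}

\vskip 2mm \noindent {\bf Mathematics Subject Classification 2020:} 35L05, 35P20, 37C83, 81Q50, 93B07

\section{Introduction and statement of results}

Our aim is to prove that in the Bunimovich stadium, a damping confined to an arbitrarily small neighborhood of one point can make waves decay at a polynomial rate. Burq and Hitrik~\cite{BH} obtained such a rate when the damping covers both wings, so that only the bouncing ball orbits are undamped. Here the undamped trajectories may also form a large hyperbolic set with singularities. We first fix the notation.

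Let $\ell>0$ be arbitrary, and let $\Omega\subset\real^2$ be the set of points at distance less than $1$ from $[-\ell,\ell]\times\{0\}$. Its closure consists of the rectangle $R=[-\ell,\ell]_x\times[-1,1]_y$ and of two half-discs, the wings. The curvature of $\partial\Omega$ jumps at the four junctions $(\pm\ell,\pm1)$. Given $0\leq a\in L^\infty(\Omega)$, we study the problem
\begin{equation}\label{wave}
(\partial_t^2-\Delta+2a\partial_t)u=0,\quad u|_{\real_+\times\partial\Omega}=0,\quad (u,D_tu)|_{t=0}=(u_0,u_1),
\end{equation}
where $D_t=-i\partial_t$. It is solved by the semigroup $e^{it{\cal A}}$ on $H^1_0\times L^2$, with
$$
{\cal A}=\begin{pmatrix}0&1\\-\Delta&2ia\end{pmatrix},\qquad D({\cal A})=(H^2\cap H^1_0)\times H^1_0,
$$
and the energy is $E(u,t)=\frac12\int_\Omega(\abs{\nabla u}^2+\abs{\partial_tu}^2)$.

The energy decays exponentially under the geometric control condition of~\cite{BLR}. Without any dynamical assumption one has the logarithmic rate of Lebeau~\cite{Le}, for data in $D({\cal A})$. Building on the work of Burq and Zworski~\cite{BZ1},~\cite{BZ2}, it was shown in~\cite{BH} that $E^{1/2}$ is $\OO(t^{-1/2})$, up to a logarithmic factor, when $a$ is continuous and positive on the closed wings. Anantharaman and L\'eautaud~\cite{AL} removed the logarithm, and observed that by~\cite{BZ1} it is enough to damp a neighborhood of one wing and of a suitable point on the other side. These results rely on the geometric control of the trajectories which are not bouncing balls.

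We shall only ask that the damping act on a relatively open set $\omega\subset\overline\Omega$ such that
\begin{equation}\label{H}
\omega\cap\partial\Omega\neq\emptyset,\qquad\omega\cap R\neq\emptyset.
\end{equation}

\noindent{\it Example}. Any neighborhood in $\overline\Omega$ of any point of a flat side satisfies (\ref{H}). The following theorem therefore applies to every $0\leq a\in C(\overline\Omega)$ which is positive at one such point.

\begin{theo}\label{T1}
Assume that $0\leq a\in L^\infty(\Omega)$ is bounded below by a positive constant on a relatively open set $\omega$ satisfying {\rm(\ref{H})}. Then for $k=1,2,\ldots$, the solutions of {\rm(\ref{wave})} satisfy
$$
E(u,t)^{1/2}\leq C_k\,t^{-k/2}\norm{(u_0,u_1)}_{D({\cal A}^k)},\qquad t\geq1.
$$
\end{theo}

To our knowledge, no rate better than the logarithmic one was available for a small $\omega$. Theorem~\ref{T1} is a consequence of the following stationary estimates. Norms without a subscript are $L^2$ norms.

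\begin{theo}\label{T2}
Let $\omega\subset\overline\Omega$ be relatively open and satisfy {\rm(\ref{H})}. There exists $C>0$ such that if $\lambda\geq2$, $u\in (H^2\cap H^1_0)(\Omega)$ and $f=(-\Delta-\lambda^2)u$, then
\begin{align}
\norm{\partial_xu}&\leq C\left((\log\lambda)\norm f+\lambda(\log\lambda)^{1/2}\norm u_{L^2(\omega)}\right),\label{main1}\\
\norm u&\leq C\left(\norm f+\lambda^{5/6}(\log\lambda)^{1/2}\norm u_{L^2(\omega)}\right).\label{main2}
\end{align}
If in addition $\omega$ meets each of the two vertical sides of $R$, then
\begin{equation}\label{main3}
\norm u\leq C\left(\norm f+(\log\lambda)^{1/2}\norm u_{L^2(\omega)}\right).
\end{equation}
\end{theo}

For instance, every normalized Dirichlet eigenfunction of frequency $\lambda\geq2$ has mass at least $c/\log\lambda$ in any fixed neighborhood of the pair of points $(\pm\ell,1)$.

\medskip
\noindent{\it Remark}. Control from small sets in the presence of hyperbolic trapping, with no pressure condition, was first obtained by Dyatlov and Jin~\cite{DJ} on hyperbolic surfaces. It was extended to Anosov surfaces by Dyatlov, Jin, and Nonnenmacher~\cite{DJN}, and Vacossin~\cite{Va} treated open hyperbolic maps. These works use the fractal uncertainty principle of Bourgain and Dyatlov~\cite{BD}, and require the dynamics to be smooth near the trapped set. In our situation the undamped trajectories, even the periodic ones, may pass through the junctions, where waves are diffracted and unstable curves are folded.

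\medskip
From~\cite{BD} and~\cite{DJ} we take the idea that a hole in phase space creates gaps at all scales in two transversal directions, in conflict with a uniqueness theorem for the Fourier transform. We shall, however, never propagate a wave for more than a bounded time. In section~\ref{S3} we show that the Husimi measure of the Neumann data is invariant under the billiard map, up to a transport of size $\lambda^{-1/2}$. For Hamiltonian flows, estimates of this kind are due to Golse and Paul~\cite{GP} and to Cotler and Hern\'andez~\cite{CH}. This makes the Husimi measure the law of a stationary random pseudo-orbit. In section~\ref{S4} we blow up the Neumann data along that pseudo-orbit, much as one does for measures in fractal geometry~\cite{Ho}, and obtain a stationary sequence of nonzero tempered distributions. The classical estimates of section~\ref{S2} give one gap in the support of each, recurrence gives infinitely many, and Beurling's gap theorem yields a contradiction. The gliding and bouncing ball orbits are treated in section~\ref{S5}.

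The rate in Theorem~\ref{T1} with $k=1$ cannot be better than $t^{-1}$ when $a$ vanishes near a bouncing ball orbit~\cite{BH},~\cite{AL}. We do not claim that the exponents $1/2$ and $5/6$ are optimal. The two conditions in (\ref{H}) ensure that the undamped chaotic trajectories stay away from the gliding and bouncing ball orbits, where hyperbolicity degenerates. We do not know whether some polynomial rate holds for every nonempty open $\omega$.

\section{The undamped trajectories}\label{S2}

Let $s\mapsto\gamma(s)$ be the counterclockwise parametrization of $\partial\Omega$ by arc length, and let $\kappa(s)\in\{0,1\}$ be the curvature. We write $e_\theta=(\cos\theta,\sin\theta)$, and $\perp$ denotes the rotation by $\pi/2$. To a point $z=(s,\sigma)$ of $M=\partial\Omega\times(-1,1)$ we attach the chord leaving $\gamma(s)$ in the direction
$$
e_\theta=\sigma\gamma'+\rho\,\gamma'^\perp,\qquad\rho=(1-\sigma^2)^{1/2}.
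$$
The billiard map $T$ is a locally bi-Lipschitz homeomorphism of $M$. It preserves $dz=ds\,d\sigma$, and it is ergodic~\cite{Bun},~\cite{CM}. Let $S\subset M$ be the union of the four vertical segments over the junctions, and let $d(z)$ be the distance from $z$ to $S$. Off $S\cup T^{-1}S$, the map $T$ coincides locally with one of finitely many maps which are smooth across these curves.

Let $B$ be the set of points $(s,0)$ with $\gamma(s)$ on a closed flat side. Let $K$ be the set of $z\in M\setminus B$ such that no chord of the full orbit of $z$ meets $\omega\cap\Omega$.

\begin{lemma}
The invariant set $K$ is compact.
\end{lemma}
\begin{proof}
It is closed in $M\setminus B$. The quantity $\abs\sigma$ is conserved during a series of reflections on one arc, or on the flat sides. A trajectory with $\abs\sigma$ close to $1$ therefore follows an arc, leaves it near a junction almost horizontally, follows a flat side, and meets the other arc at a small angle. It thus follows all of $\partial\Omega$, and meets $\omega$. If $z\notin B$ is close to $B$, then one of $z$, $Tz$, $T^2z$ lies over a flat side, with $\sigma\neq0$ small. In one time direction or the other, the trajectory moves by small horizontal steps across a fixed disc contained in $\omega\cap R$.
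\end{proof}

We fix compact subsets $N_0$, $N$, $N'$ of $M\setminus B$ which are neighborhoods of $K$, of $N_0$, and of $N\cup TN\cup T^{-1}N$, respectively. The estimates below hold along pieces of orbits in any fixed compact subset of $M\setminus B$.

We shall express the hyperbolicity of $T$ by a quadratic form, in the spirit of~\cite{Wo}. Write tangent vectors as $\zeta=(t,\tau)=(\delta s,\delta\sigma)$, put $\alpha=\delta\theta$, and let $L$ be the length of the chord. With primes referring to $Tz$, the vector $\zeta'=DT\,\zeta$ is given by
\begin{equation}\label{lin}
\alpha=\kappa t-\tau/\rho=\kappa't'+\tau'/\rho',\qquad\rho't'=-\rho t+L\alpha.
\end{equation}
Put $Q(\zeta)=(t-2\kappa t)\tau$. Since $\kappa t\,(t-\kappa t)=0$, we have $\rho\alpha(\alpha-t)=Q(\zeta)+\tau^2/\rho$ and $\rho'\alpha(t'-\alpha)=Q(\zeta')-\tau'^2/\rho'$. Hence
\begin{equation}\label{Q}
Q(\zeta')-Q(\zeta)=\tau^2/\rho+\tau'^2/\rho'+(L-\rho-\rho')\alpha^2.
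\end{equation}
If $c$ and $c'$ are the projections of the endpoints of the chord on $[-\ell,\ell]\times\{0\}$, then $L-\rho-\rho'=(c'-c)\cdot e_\theta\geq0$. The right hand side of (\ref{Q}) is positive definite when the chord joins an arc and a flat side, or two different arcs. In a compact subset of $M\setminus B$ this happens at least once in every $n_0$ steps, for some $n_0$, so that
\begin{equation}\label{Qn}
Q(DT^{n_0}\zeta)\geq Q(\zeta)+c\abs\zeta^2.
\end{equation}
All this remains true for orbits meeting $S$, if at each visit $\kappa$ is given either of its one-sided values.

We call $\zeta$ unstable if $Q(\zeta)\geq0$ and $\abs\tau\leq\abs t$, and stable if $Q(\zeta)\leq0$ and $\abs\tau\leq\abs t$. By (\ref{Q}), the vectors $\zeta_j=DT^j\zeta$, $j\geq1$, are unstable as soon as
\begin{equation}\label{cone}
Q(\zeta)+\tau^2\geq0.
\end{equation}
Since $\abs{Q(\zeta_j)}\leq\abs{\zeta_j}^2$ and $\abs{\zeta_{j+1}}\asymp\abs{\zeta_j}$, it then follows from (\ref{Qn}) that for some $\Lambda>1$,
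\begin{equation}\label{hyp}
Q(\zeta_j)\asymp\abs{\zeta_j}^2\quad(j>n_0),\qquad\abs{\zeta_k}\geq c\Lambda^{k-j}\abs{\zeta_j}\quad(0\leq j\leq k).
\end{equation}
The same holds for $T^{-1}$, with $-Q$ in place of $Q$. In particular, for $n>n_0$ the preimage of a vertical vector under $DT^n$ is stable, is contracted by $DT^n$, and is uniformly transversal to the unstable vectors. Therefore $\norm{DT^n}\asymp\abs{\zeta_n}/\abs\zeta$ for every unstable $\zeta\neq 0$, for example for $\zeta=(1,0)$. We can write
\begin{equation}\label{fact}
DT^n(z)=\begin{pmatrix}1&0\\ \eta_n&1\end{pmatrix}\begin{pmatrix}J_n&0\\0&1/J_n\end{pmatrix}\begin{pmatrix}1&\beta_n\\0&1\end{pmatrix},\qquad\abs{\eta_n}\leq1,
\end{equation}
and we have $\norm{DT^{k-j}(T^jz)}\asymp\abs{J_k/J_j}\geq c\Lambda^{k-j}$. The image of $(-\beta_m,1)$ is vertical at time $m$, and has size $\OO(\Lambda^{-n})$ at time $n\leq m$. Hence
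\begin{equation}\label{beta}
1\leq(1-2\kappa)\beta_n\leq C,\qquad\abs{\beta_m-\beta_n}\leq C\Lambda^{-2n},\qquad m\geq n>n_0.
\end{equation}
If the factors $DT(T^iz)$, $j\leq i<k$, are perturbed by matrices of norms $\delta_i$, we see by expanding the product that it changes by at most
\begin{equation}\label{pert}
C\Big(\exp\Big(C\sum\delta_i\Big)-1\Big)\abs{J_k/J_j}.
\end{equation}

An unstable curve is a Lipschitz graph $\sigma=\sigma(s)$, disjoint from $S$, with unstable tangents. It is transversal to $T^{-1}S$, so its image is a finite union of unstable curves and points of $S$. If $T^j\Gamma$ is an unstable curve for $0\leq j<n$, then its length is $\OO(\Lambda^{j-n})$, and (\ref{pert}) shows that $\norm{DT^n}$ varies on $\Gamma$ by at most a bounded factor. We refer to this as bounded distortion.

We shall also use the following fact.
\begin{itemize}
\item[($*$)] Let $q\in K$, and let $\zeta\neq0$ be small and satisfy (\ref{cone}) at $q+\zeta$. Then the images of the segment $(q,q+\zeta]$ under $T^j$, $j=1,2,\ldots$, are unstable curves, for as long as they are shorter than the distance from $T^jq$ to the components of $S$ not containing $T^jq$.
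\end{itemize}
Indeed, no piece of such an image is vertical, and $s$ is strictly monotone on every piece outside $S$, so the image cannot return to the component of $S$ from which it may start. Taking $\zeta$ vertical, and recalling that $T^k$ is Lipschitz, we find that near each $q\in K\cap S\cap T^{-k}S$, $k\geq1$,
\begin{equation}\label{trans}
d(z)+d(T^kz)\geq c_{q,k}\abs{z-q}.
\end{equation}
Thus $K\cap S\cap T^{-k}S$ is finite, and the set ${\cal P}$ of periodic points in $K\cap S$ is at most countable.

Let now $h>0$ be small and $0<\nu\leq1$. We say that $(p,n)$ is a {\it $\nu$-tube} if the points $p_j=T^jp$ satisfy
$$
p_j\in N\quad(0\leq j<n),\qquad d(p_j)\geq\eps_j:=\nu\sqrt h\,\abs{J_j(p)}\quad(0\leq j\leq n).
$$
The tube {\it exits} if $p_n\notin N$. Since $d$ is bounded, $\sum\eps_j\leq C$ and $n\leq C_\nu\log(1/h)$.

\begin{lemma}\label{tube}
There is $c_0>0$, independent of $\nu$ and $h$, with the following property. If $(p,n)$ is a $\nu$-tube and the points $z_k,\ldots,z_n$ satisfy
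\begin{equation}\label{follow}
\frac{\abs{z_k-p_k}}{\eps_k}+\sum_{j=k}^{n-1}\frac{\abs{z_{j+1}-Tz_j}}{\eps_{j+1}}\leq c_0,
\end{equation}
then $\abs{z_j-p_j}\leq\eps_j/2$ and $\norm{DT(z_{n-1})\cdots DT(z_j)}\asymp\eps_n/\eps_j$ for $k\leq j\leq n$. If the tube exits, then $z_n\notin N_0$.
\end{lemma}
\begin{proof}
We show by induction that $\abs{z_j-p_j}\leq C_1c_0\eps_j$. When this holds and $C_1c_0$ is small, the segment $[p_j,z_j]$ and its image avoid $S$, and
$$
z_{j+1}-p_{j+1}=DT(p_j)(z_j-p_j)+\OO(\abs{z_j-p_j}^2)+(z_{j+1}-Tz_j).
$$
Summing the errors gives $\abs{z_{j+1}-p_{j+1}}/\eps_{j+1}\leq C(c_0+C_1^2c_0^2\sum\eps_i)$. This closes the induction if $C_1=2C$ and $c_0$ is small. The statement on derivatives follows from (\ref{pert}), and the last one from $\eps_n\leq C$.
\end{proof}

\begin{lemma}\label{exit}
For all $\nu,\delta>0$ there is $\nu'>0$, independent of $h$, such that if $(p,n)$ is a $\nu$-tube with $\sqrt h\,\abs{J_n(p)}\geq\delta$, then an exiting $\nu'$-tube starts at some point $p+(\sqrt h\,t,0)$ with $\abs t<1$.
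\end{lemma}
\begin{proof}
We first claim that every unstable curve $\Gamma\subset N$ has a point whose forward orbit leaves $N$. Assume not. The points $z$ within distance $\eps$ of the middle half of $\Gamma$ fill an area at least $c\eps$. For a constant $C_2$ to be chosen, discard those for which $d(T^jz)\leq C_2\eps\Lambda^{-j}$ for some $j\geq0$. Since $T$ preserves area, the indices $j\geq j_0$ remove an area $\OO(\eps\Lambda^{-j_0})$. Each index $j<j_0$ removes an area $o(\eps)$, because $\Gamma\cap T^{-j}S$ is finite. For $j_0$ large and $\eps$ small, a set of positive area remains.

Let $z$ belong to this set. We show by induction that $T^nz\in N'$ for all $n$. This is clear for $n\leq n_0+1$. Assuming it up to time $n>n_0$, let a vertical segment through $T^nz$ grow until its preimage under $T^n$ has length $C_1\eps$ on each side of $z$. By (\ref{hyp}) for $T^{-1}$, the preimage passing through $T^jz$ has length at most $C_2\eps\Lambda^{-j}$, with $C_2$ depending on $C_1$, so it never reaches $S$. The last preimage is uniformly transversal to $\Gamma$, and meets $\Gamma$ if $C_1$ is large. Thus $T^nz$ is within $C_2\eps$ of $T^n\Gamma$, and $T^{n+1}z\in N'$. Since $M\setminus N'$ has positive area, this contradicts ergodicity, and the claim follows.

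Only finitely many points of $\Gamma$ reach $S$ within a given time. The point in the claim can therefore be chosen so that its orbit avoids $S$ up to its exit, and this is an open condition. By the Arzel\`a--Ascoli theorem, for each $\delta_1>0$ there are then $n_1$ and $\nu_1>0$ such that every unstable curve in $N$ of length at least $\delta_1$ has a point which leaves $N$ within $n_1$ steps, staying at distance at least $\nu_1$ from $S$.

Now apply Lemma~\ref{tube} to the orbits of the points $p+(\sqrt h\,t,0)$, $\abs t\leq c_0\nu$. If one of them leaves $N$ by time $n$, it gives an exiting $c\nu$-tube. Otherwise their images at time $n$ form an unstable curve in $N$ of length at least $c\nu\delta$, to which the preceding paragraph applies. During the additional steps, $\sqrt h\,\abs{J_j}$ is at most $C^{n_1+1}/\nu$, and the lemma follows.
\end{proof}

\section{Reduction to the boundary}\label{S3}

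Put $h=1/\lambda$, let $(-\Delta-\lambda^2)u=f$, and let $v=h\partial_\nn u\in L^2(\partial\Omega)$, where $\nn$ is the exterior normal. We extend $u$ by zero outside $\Omega$. For a smooth real vector field $X$ and a smooth real function $\varphi$, integration by parts over $\Omega$ gives
\begin{align}
2\Re\!\int\sum_{i,j}\partial_iX_j\,h\partial_iu\,\overline{h\partial_ju}&=\int_{\partial\Omega}X\cdot\nn\,\abs v^2+\frac{h^2}2\int(\Delta\,{\rm div}X)\abs u^2\nonumber\\
&\qquad+h^2\Re\!\int f\,(2X\overline u+({\rm div}X)\overline u),\label{rel}\\
\int\varphi\,(\abs{h\nabla u}^2-\abs u^2)&=\frac{h^2}2\int(\Delta\varphi)\abs u^2+h^2\Re\!\int\varphi f\overline u.\label{equi}
\end{align}
We begin with some a priori bounds. The use of the fields $x\partial_x$ and $\varphi(x)y\partial_y$ comes from~\cite{BHW}.

\begin{lemma}\label{apriori}
Assume that $\norm{h\partial_xu}+h\norm f\leq2$, and put $\delta=h^{1/3}$. Then $u$, $h\nabla u$ and $v$ are $\OO(1/h)$ in $L^2$, and
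\begin{gather}
\int_{\partial\Omega}(\abs x-\ell)_+\abs v^2\leq C,\qquad\int_{\partial\Omega\cap\{\abs{\abs x-\ell}\leq3\delta\}}\abs v^2\leq Ch^{-4/3},\label{ap1}\\
\sup_{\abs x\geq\ell-4\delta}\norm{u(x,\cdot)}+\norm{h\partial_xu(\pm\ell,\cdot)}\leq Ch^{-5/6}.\label{ap2}
\end{gather}
\end{lemma}
\begin{proof}
We have $\norm{u(x,\cdot)-u(x',\cdot)}\leq2h^{-1}\abs{x-x'}^{1/2}$. This bounds $u$, and (\ref{equi}) bounds $h\nabla u$. The field $x\partial_x$ in (\ref{rel}) gives the first part of (\ref{ap1}). If $\varphi=\varphi(x)$ satisfies $\varphi^{(j)}=\OO(\delta^{-j})$, then (\ref{rel}) with $X=\varphi y\partial_y$, together with (\ref{equi}), gives
\begin{equation}\label{vert}
2\int\varphi\abs u^2=\int_{\partial\Omega}\varphi y^2\abs v^2+\OO(h^{-4/3}).
\end{equation}
The choice $\varphi=1$ completes the bound on $v$. Choosing $\varphi=0$ for $\abs x\leq\ell+\delta$ and $\varphi=1$ for $\abs x\geq\ell+2\delta$, we get $\int\varphi\abs u^2=\OO(h^{-4/3})$. Every interval of length $\delta$ in $\{\abs x\geq\ell+2\delta\}$ thus contains a point where $\norm{u(x,\cdot)}=\OO(h^{-5/6})$, and the first part of (\ref{ap2}) follows.

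Finally, let $\varphi\geq 0$ be supported where $\abs{\abs x-\ell}\leq4\delta$, and equal to $1$ where $\abs{\abs x-\ell}\leq3\delta$. The norm of $u$ on the support of $\varphi$ is $\OO(h^{-2/3})$, so (\ref{vert}) gives the second part of (\ref{ap1}). Also $\norm{h\partial_x(\varphi u)}=\OO(1)$, and since $\Omega$ is convex, $\norm{h\partial_x^2(\varphi u)}\leq\norm{h\Delta(\varphi u)}=\OO(h^{-5/3})$. Twice the product of the last two bounds controls $\norm{h\partial_xu(\pm\ell,\cdot)}^2$.
\end{proof}

Fix a real $g\in C_0^\infty((-1,1))$ with $\norm g=1$. For $\zeta=(t,\tau)$ and $F\in{\cal S}'(\real)$, put
$$
\pi(\zeta)F(t')=e^{i\tau(t'-t)}F(t'-t),\qquad\VV F(\zeta)=\ang{F,\pi(\zeta)g}.
$$
For $w\in L^2(\partial\Omega)$ and $z=(s,\sigma)\in T^*\partial\Omega$, we define the profile of $w$ at $z$, and the wave packet transform, by
$$
w_z(t)=h^{1/4}e^{-i\sigma t/\sqrt h}\,w(s+\sqrt h\,t),\qquad Vw(z)=\ang{w_z,g}.
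$$
The map $V$ is an isometry into $L^2(T^*\partial\Omega,d_hz)$, where $d_hz=dz/(2\pi h)$. Moreover $w_{z+\sqrt h\zeta}=\pi(\zeta)^{-1}w_z$ up to a constant of modulus one, so that $\abs{\VV w_z(\zeta)}=|Vw(z+\sqrt h\,\zeta)|$.

We shall test the equation against beams. Let $b\in C_0^\infty(\real)$. To the line $\{{\bf x};\,{\bf x}\cdot e_\theta^\perp=r\}$, oriented by $e_\theta$, we associate the solution
$$
E({\bf x})=(2\pi h)^{-1/2}\int e^{i{\bf x}\cdot e_\vartheta/h}\,e^{-ir(\vartheta-\theta)/h}\,h^{-1/4}\,b\Big(\frac{\vartheta-\theta}{\sqrt h}\Big)\,d\vartheta
$$
of $(\Delta+\lambda^2)E=0$. It is $\OO(h^\infty)$ on compact sets disjoint from the line. When $F$ is supported in $\Omega$, the trace inequality on large circles gives $\int|\widehat F(e_\vartheta/h)|^2d\vartheta\leq Ch\norm F^2$. By the Cauchy--Schwarz inequality and Plancherel's theorem in $r$,
\begin{equation}\label{bessel}
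\sup_{\theta,r}\abs{\ang{F,E}}^2+\int\abs{\ang{F,E}}^2\frac{d\theta\,dr}{2\pi h}\leq C\norm F^2.
\end{equation}
Let $E_z^\pm$ be the beam on the line through $\gamma(s)$ with direction $e_\theta=\sigma\gamma'\pm\rho\gamma'^\perp$. Then $E_z^+=E_{Tz}^-$, and $\abs{d\theta\,dr}=dz$.

For $z$ in a compact subset of $M$, put $\varpi=\gamma(s)\cdot e_\theta$. Let $G_z^\pm$ be the profile at $z$ of $\rho^{1/2}e^{-i\varpi/h}E_z^\pm|_{\partial\Omega}$, cut off smoothly to $\sqrt h\,\abs t\leq\delta_0$, with $\delta_0$ small and fixed. Apart from the cutoff, $G_z^\pm(t)=(\rho/2\pi)^{1/2}\int e^{i\Phi}b(\alpha)\,d\alpha$, where, with $\vartheta=\theta+\sqrt h\,\alpha$,
\begin{align*}
\Phi&=\varpi\,\frac{\cos(\sqrt h\,\alpha)-1}h+r\,\frac{\sin(\sqrt h\,\alpha)-\sqrt h\,\alpha}h+t\,\gamma'(s)\cdot\frac{e_\vartheta-e_\theta}{\sqrt h}\\
&\qquad+\frac{\gamma(s+\sqrt h\,t)-\gamma(s)-\sqrt h\,t\gamma'(s)}h\cdot e_\vartheta\\
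&=-\varpi\alpha^2/2\mp\rho t\alpha\pm\rho P(t)+\OO(\sqrt h\,\ang t^3).
\end{align*}
Here $P''(t)=\kappa(s+\sqrt h\,t)$ and $P(0)=P'(0)=0$. We have $\abs{\partial_\alpha\Phi}\geq c\abs t-C$, and the higher derivatives in $\alpha$ are bounded. Integrating by parts in $\alpha$, we see that $G_z^\pm$ is smooth in $\sigma$, is $C^1$ and piecewise smooth in $t$ with a break only at a junction, and that all its derivatives in $t$ and $\sigma$ are $\OO(\ang t^{-\infty})$ uniformly. Combining this decay with the expansion of $\Phi$, we get
\begin{equation}\label{model}
G_z^\pm=M_z^\pm b+\OO(h^{1/4}\ang t^{-\infty}),
\end{equation}
also after differentiation in $\sigma$, where $M_z^\pm$ is the unitary operator
$$
M_z^\pm b(t)=\Big(\frac\rho{2\pi}\Big)^{1/2}e^{\pm i\rho P(t)}\int e^{-i\varpi\alpha^2/2\mp i\rho t\alpha}\,b(\alpha)\,d\alpha.
$$
Only the derivatives of order two or more of $G_z^\pm$ jump at a junction, so integration by parts in $t$ gives, for every $m$,
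\begin{equation}\label{kernel}
\abs{\VV G_z^\pm(t,\tau)}\leq C_m\ang t^{-m}\left(\ang\tau^{-m}+\ang{d(z)/\sqrt h}^{-m}\ang\tau^{-3}\right).
\end{equation}
We put $V^\pm w(z)=\ang{w_z,G_z^\pm}$.

\begin{lemma}\label{window}
Let $\norm b=1$. For Lipschitz functions $\varphi$ supported in a fixed compact subset of $M$,
$$
\abs{\int\varphi\left(\abs{V^\pm w}^2-\abs{Vw}^2\right)\dz}\leq C\left(\sqrt h\,\Lip\varphi+h^{1/4}\sup\abs\varphi\right)\norm w^2.
$$
\end{lemma}
\begin{proof}
Let $\chi\in C_0^\infty(M)$ be real and equal to $1$ on the compact set, and put $A=\chi V^\pm$. The kernel of $AV^*$ at $(z,z+\sqrt h\,\zeta)$ is bounded by (\ref{kernel}), which remains integrable after multiplication by $\abs\zeta$. By Schur's test, $AV^*$ is bounded and $[\varphi,AV^*]=\OO(\sqrt h\,\Lip\varphi)$. Since $V^*V=1$,
$$
A^*\varphi A=A^*A\,V^*\varphi V+\OO(\sqrt h\,\Lip\varphi).
$$
The same is true for $A_0=\chi V$, so it suffices to show that $A^*A-A_0^*A_0=\OO(h^{1/4})$.

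The kernel of $A^*A$ is $(2\pi h)^{-1}\int e^{i\sigma(s_1-s_2)/h}\,m(s_1,s_2,\sigma)\,d\sigma$, where
$$
m=\int\chi(z)^2\,G_z^\pm\Big(\frac{s_1-s}{\sqrt h}\Big)\,\overline{G_z^\pm\Big(\frac{s_2-s}{\sqrt h}\Big)}\,\frac{ds}{\sqrt h}.
$$
The function $\abs{M_z^\pm b}^2$ has integral $1$, and depends on $s$ only through the Lipschitz function $\varpi$. By (\ref{model}) we therefore have $m=\chi(s_1,\sigma)^2+\OO(h^{1/4}+\abs{s_1-s_2}/\sqrt h)$, also after differentiation in $\sigma$, and likewise for $A_0$. The difference of the two kernels is thus bounded by
$$
Ch^{-1}\ang{(s_1-s_2)/h}^{-3}\left(h^{1/4}+\abs{s_1-s_2}/\sqrt h\right),
$$
and Schur's test concludes the proof.
\end{proof}

We shall prove (\ref{main1}) by contradiction. For bounded $\lambda$, all three estimates of Theorem~\ref{T2} follow from compactness and unique continuation. If (\ref{main1}) fails, there is therefore a sequence of solutions, with $h\to0$, such that
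\begin{equation}\label{contra}
\norm{h\partial_xu}=1,\qquad h\norm f+\norm u_{L^2(\omega)}^2=o(1/\abs{\log h}).
\end{equation}
We assume (\ref{contra}) until the proof of (\ref{main1}) is complete, and pass freely to subsequences.

The function $v$ may be large near $B$, and we first remove that part of it. Let ${\cal C}\subset M\setminus B$ be compact, let $\chi\in C_0^\infty(M\setminus B;[0,1])$ be equal to $1$ near ${\cal C}\cup T{\cal C}$, and put $w=V^*\chi Vv$. On ${\cal C}\cup T{\cal C}$ we have
\begin{equation}\label{far}
V(v-w)=\OO(h^\infty),\qquad V^\pm(v-w)=\OO(h^{1/4})\ \hbox{ in }L^\infty\cap L^2(d_hz).
\end{equation}
The first bound is clear. For the second, write $v-w=V^*(1-\chi)Vv$ and use (\ref{kernel}). The result is $\OO(h^\infty)$ unless $d(z)\leq h^{1/3}$. In that case only the part of $v$ estimated in the second half of (\ref{ap1}) matters, with $\abs\tau\geq c/\sqrt h$. The Cauchy--Schwarz inequality gives $\OO(h^{-2/3}h^{5/4})$, on a set of $d_hz$-measure $\OO(h^{-2/3})$, and (\ref{far}) follows.

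Green's formula reads $\int_{\partial\Omega}v\,\overline{E_z^+}=-h\ang{f,E_z^+}$. Together with (\ref{bessel}) and (\ref{far}), it shows that
\begin{equation}\label{green}
{\cal R}_b:=\rho^{-1/2}e^{-i\varpi/h}V^+w+\left(\rho^{-1/2}e^{-i\varpi/h}V^-w\right)\circ T=o(1/\abs{\log h})
\end{equation}
in $L^\infty({\cal C})\cap L^2({\cal C},d_hz)$.

\begin{prop}\label{husimi}
The measures $m_h=\rho^{-1}\abs{Vv}^2d_hz$ have the following properties.
\begin{itemize}
\item[\rm(a)] They are uniformly bounded on compact subsets of $M\setminus B$.
\item[\rm(b)] Uniformly for $\varphi$ supported in a fixed compact subset of $M\setminus B$,
$$
\int(\varphi\circ T-\varphi)\,dm_h=\OO(\sqrt h)\,\Lip\varphi+o(1/\abs{\log h})\sup\abs\varphi.
$$
\item[\rm(c)] Every compact subset of $M\setminus(B\cup K)$ has $m_h$-measure $o(1/\abs{\log h})$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose that $m_h=\OO(h^{-r})$ locally in $M\setminus B$, which is true for $r=2$. Then $\norm w^2=\OO(h^{-r})$. For a fixed $0\leq\varphi\in\Lip$ with compact support in $M\setminus B$, Lemma~\ref{window} and (\ref{green}) give
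$$
\int\varphi\circ T^{\pm1}\,dm_h\leq2\int\varphi\,dm_h+\OO(1+h^{1/4-r}).
$$
By (\ref{ap1}), $m_h$ is locally bounded over the open arcs, and every orbit in $M\setminus B$ visits them. Hence $m_h=\OO(1+h^{1/4-r})$ locally, and (a) follows by iteration. Now $w$ is bounded in $L^2$, and Lemma~\ref{window} and (\ref{green}) give (b).

In view of (b), it is enough to prove (c) near a point $z_0$ whose chord meets $\omega\cap\Omega$. Let $\psi\in C^\infty(\real^2)$ be $1$ near the initial point of the chord and $0$ near its endpoint, and such that near the chord, $\nabla\psi$ is supported in a small disc in $\omega\cap\Omega$. Let $\psi_1\in C_0^\infty(\omega\cap\Omega)$ be $1$ near that disc. For $z$ near $z_0$, Green's formula for $\psi u$ gives
$$
\rho^{-1/2}e^{-i\varpi/h}V^+v(z)=\ang{F,E_z^+}+\OO(h^\infty),\qquad F=\psi_1h[\Delta,\psi]u-h\psi f.
$$
By (\ref{equi}), $\norm F\leq C(\norm u_{L^2(\omega)}+h\norm f)$. We conclude by (\ref{bessel}), (\ref{contra}), (\ref{far}), and Lemma~\ref{window}.
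\end{proof}

\section{Absence of concentration on the trapped set}\label{S4}

The following result is the main step.

\begin{prop}\label{core}
We have $m_h(N_0)\to0$.
\end{prop}

Assume, on the contrary, that $m_h(N_0)\geq c>0$. Let $w$ be the bounded sequence associated above with ${\cal C}=N'$, and let $\chi_0\geq0$ be a smooth function supported in $N_0$ and equal to $1$ near $K$. Let $\mu_h$ be the probability measure proportional to $\chi_0\rho^{-1}\abs{Vw}^2d_hz$. By (\ref{far}) and Proposition~\ref{husimi}, the normalizing constant is bounded above and below. We may assume that $\mu_h$ converges weakly to a $T$-invariant probability measure $\mu$ on $K$.

Since $\chi_0\circ T-\chi_0$ vanishes near $K$, parts (b) and (c) of Proposition~\ref{husimi} give, for all Lipschitz $\varphi$,
$$
\abs{\int(\varphi\circ T-\varphi)\,d\mu_h}\leq C\sqrt h\,\Lip\varphi+L_h^{-1}\sup\abs\varphi,\qquad L_h/\abs{\log h}\to\infty.
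$$
By Kantorovich--Rubinstein duality, the cost of transporting $T_*\mu_h$ to $\mu_h$ is bounded, for the distance $\min(\abs{z-z'}/\sqrt h,L_h)$. A transport plan gives the law of a pair $(z_0,z_1)$ with both marginals equal to $\mu_h$. It extends to a stationary Markov chain $(z_j)_{j\in{\bf Z}}$ in $N_0$, with
\begin{equation}\label{noise}
z_{j+1}=Tz_j+\sqrt h\,\xi_j,\qquad\EE\min(\abs{\xi_j},L_h)\leq C.
\end{equation}
In particular, $(z_k-T^kz_0)/\sqrt h$ is bounded in probability for each $k$.

The measure $\mu$ might charge $S$. The next two lemmas deal with this possibility.

\begin{lemma}\label{thin}
Let $Z_h\subset M$ be Borel sets such that, uniformly for $z\in Z_h$, we have $d(z)\to0$, and $(\sqrt h+d(z))/\abs{z-q}\to0$ for each fixed $q\in{\cal P}$. Then $\mu_h(Z_h)\to0$.
\end{lemma}
\begin{proof}
Suppose that $\mu_h(Z_h)\geq c$. Considering the events $\{z_j\in Z_h\}$ for $0\leq j\leq2/c$, we find $k\geq1$ and $A$ such that the event
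$$
z_0\in Z_h,\quad z_k\in Z_h,\quad|z_k-T^kz_0|\leq A\sqrt h
$$
has probability bounded below. The law of $z_0$ on this event has a nonzero limit, which is dominated by $\mu$ and carried by the finite set $K\cap S\cap T^{-k}S$. Let $q$ be an atom of this limit. It is an atom of the finite invariant measure $\mu$, so $q$ and $T^kq$ belong to ${\cal P}$. Choose outcomes in the event with $z_0\to q$. Then (\ref{trans}) gives
$$
c\abs{z_0-q}\leq d(z_0)+d(z_k)+A\sqrt h=o\left(\abs{z_0-q}+|z_k-T^kq|\right)=o(\abs{z_0-q}),
$$
which is absurd.
\end{proof}

We next describe how limits of profiles are transported. Let ${\cal Y}\subset{\cal S}'(\real)$ be the Hilbert space with norm $\norm{\ang\zeta^{-2}\VV F}$. A set on which $\norm{\ang\zeta^{-3/2}\VV F}$ is bounded is precompact in ${\cal Y}$. By (\ref{kernel}), the functions $G_z^\pm$ are bounded in the dual of ${\cal Y}$. Suppose that $z=z(h)$ converges to a point of $K$, that the functions $P$ at $z$ and at $Tz$ converge, and that for some constants $c_h$,
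$$
c_h\,\rho(z)^{-1/2}w_z\to F,\qquad c_h\,\rho(Tz)^{-1/2}w_{Tz}\to F'\quad\hbox{in }{\cal Y},
$$
while $c_h{\cal R}_b(z)\to0$ for all $b$ in a dense subset of ${\cal S}(\real)$. Let $M^+$ and $M^-$ be the limits of $M_z^+$ and $M_{Tz}^-$. By (\ref{model}) and (\ref{green}), $\ang{F',M^-b}=c\ang{F,M^+b}$, where $\abs c=1$ and $c$ is independent of $b$. If $F,F'\in L^2$, or if both limits of $P$ are quadratic, this means that
\begin{equation}\label{step}
F'=c\,UF,\qquad U=M^-(M^+)^{-1}.
\end{equation}
Under the unitary identifications $M^\pm$, we have the operator identities
\begin{equation}\label{heis}
\pm\rho t=D_\alpha-\varpi\alpha,\qquad\alpha=P'(t)\mp D_t/\rho.
\end{equation}
As $\varpi$ increases by $L$ along the chord, these give (\ref{lin}), with $\tau$ replaced by $D_t$ and $\kappa t$ by $P'(t)$. In particular, when both limits of $P$ are quadratic, $U$ is a metaplectic operator for the matrix $\lim DT(z)$.

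\begin{lemma}\label{planck}
For every $A>0$ we have $\mu_h(d(z)\leq A\sqrt h)\to0$.
\end{lemma}
\begin{proof}
It suffices to show that $\mu_h(\abs{z-q}\leq A\sqrt h)\to0$ for all $q\in{\cal P}$ and all $A$. Indeed, we can then let $A_h\to\infty$ so slowly that the discs of radius $A_h\sqrt h$ about the first $A_h$ points of ${\cal P}$ have total measure $o(1)$, and apply Lemma~\ref{thin} to the rest of $\{d\leq A\sqrt h\}$.

Suppose that this fails for some $q$. Since $w$ is bounded in $L^2$, we may assume that $\rho(T^jq)^{-1/2}w_{T^jq}$ converges in ${\cal Y}$ to some $F_j\in L^2(\real)$. The sequence $F_j$ is periodic, $F_0\neq0$, and $F_{j+1}=c_jU_jF_j$ by (\ref{step}). At $T^jq$ the limit of $P'(t)$ is $\kappa t$, where $\kappa$ is the curvature on the side given by the sign of $t$. With this convention, (\ref{lin}) defines bi-Lipschitz, piecewise linear maps of $\real^2$. Let ${\bf A}$ be their composition over a large number of periods, and let ${\bf U}$ be the corresponding product of the $c_jU_j$, so that ${\bf U}F_0=F_0$. Applying (\ref{hyp}) forward or backward according to the sign of $Q(\zeta)$, we can arrange that
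\begin{equation}\label{ten}
\max(\abs{{\bf A}\zeta},|{\bf A}^{-1}\zeta|)\geq10\abs\zeta.
\end{equation}

We claim that $tF_0$ and $D_tF_0$ belong to $L^2$. The operator ${\bf U}$ is a product of metaplectic operators and of multiplications by $e^{-i\rho P}$. If $O$ is one of these factors or its inverse, and $o$ is the corresponding map of $\real^2$, then the kernel of $\VV O\VV^*$ at $(o(\zeta)+(t,\tau),\zeta)$ is $\OO(\ang t^{-3}\ang\tau^{-3})$, as in (\ref{kernel}). By Schur's test and unitarity, $\norm{\varphi\VV OF}\leq\norm{(\varphi\circ o)\VV F}+C(\Lip\varphi)\norm F$ for bounded Lipschitz $\varphi$. It follows that
\begin{equation}\label{comm}
\norm{(\varphi\circ{\bf A}^{\pm1})\VV F_0}\leq\norm{\varphi\VV F_0}+C\,\Lip\varphi.
\end{equation}
The Lipschitz functions $\varphi_\pm(\zeta)=(|{\bf A}^{\pm1}\zeta|-2\abs\zeta)_+$ satisfy $\varphi_\pm\circ{\bf A}^{\pm1}\geq8\varphi_\pm$ and $\varphi_++\varphi_-\geq8\abs\zeta$, by (\ref{ten}). If $I(r)=\norm{\min(\varphi_\pm,r)\VV F_0}$, then (\ref{comm}) gives $8I(r)\leq I(8r)+C$. By dominated convergence, $I(r)=o(r)$ as $r\to\infty$. Iterating, we get $I(r)\leq C/7$ for all $r$. Hence $\abs\zeta\VV F_0\in L^2$, which is the claim.

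This regularity is preserved by the $U_j$. By (\ref{heis}), the vectors $tF_j$, $P'F_j$, $D_tF_j$, and their analogues for $F_{j+1}$ pulled back by $c_jU_j$, satisfy the linear relations (\ref{lin}). Since $P'(t)(t-P'(t))=0$, the derivation of (\ref{Q}) applies to them, with products replaced by real parts of scalar products. Thus $\Re\ang{(t-2P')F_j,D_tF_j}$ increases by at least $\norm{D_tF_j}^2$ from $j$ to $j+1$. By periodicity, $D_tF_0=0$, so $F_0=0$. This is a contradiction.
\end{proof}

By Lemma~\ref{planck} and (\ref{noise}), if $A_h\to\infty$ slowly enough, the set
$$
{\cal G}_h=\left\{z;\ d(T^jz)\geq A_h\sqrt h\ \hbox{ and }\ {\rm dist}(T^jz,K)\leq1/A_h\ \hbox{ for }\abs j\leq A_h\right\}
$$
satisfies $\mu_h({\cal G}_h)\to1$. For fixed $k$, the matrix $DT^k$ is constant up to $o(1)$ within distance $\OO(\sqrt h)$ of a point of ${\cal G}_h$.

We now show that close to most points, there is a region whose images carry very little mass.

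\begin{lemma}\label{holes}
Let $\delta>0$. Along a subsequence, there exist $\nu\in(0,1)$, sets ${\cal E}_h\subset{\cal G}_h$ with $\mu_h({\cal E}_h)\geq1-\delta$, and points $p(z)=z+(\sqrt h\,t(z),0)$, $\abs{t(z)}\leq2$, defined for $z\in{\cal E}_h$, such that the functions
$$
\Theta_k(z')=\sup\left\{\abs{J_k(p)};\ p\in p({\cal E}_h),\ |z'-T^kp|<\nu\sqrt h\,\abs{J_k(p)}\right\},
$$
with $\sup\emptyset=0$, satisfy $\displaystyle\lim_{k\to\infty}\limsup_{h\to0}\int\Theta_k\,d\mu_h=0$.
\end{lemma}
\begin{proof}
Let $\nu_*(z)$ be the supremum of those $\nu$ for which an exiting $\nu$-tube starts at some point $z+(\sqrt h\,t,0)$, $\abs t<2$. We may assume that the law of $\nu_*$ converges. There are then $\nu_0>0$ and $\nu_h\to0$ such that $\mu_h(\nu_h<\nu_*\leq\nu_0)\leq\delta/2$. We let ${\cal E}_h$ be the set of $z\in{\cal G}_h$ such that $\nu_*(z)>\nu_0$ or $\nu_*(z)\leq\nu_h$. In the first case, we take for $p(z)$ the starting point of an exiting $\nu_0$-tube, chosen measurably.

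Consider the second case. Let $\Gamma$ be the horizontal segment of center $z$ and half-length $\sqrt h$, and let $n$ be the first time at which $T^n\Gamma$ meets $S$. By bounded distortion, the orbit of $z$ forms a $c$-tube for as long as the images of $\Gamma$ avoid $S$ and remain short. Since $\nu_*(z)\leq\nu_h$, this tube cannot exit, and by Lemma~\ref{exit} it cannot reach any fixed size. Hence $n$ is finite, and
$$
\eps:=\sqrt h\,\abs{J_{n-1}(z)}\to0
$$
uniformly in $z$. Also $n\to\infty$, since $z\in{\cal G}_h$. By transversality, $T^n\Gamma$ meets $S$ at a single point $z^*$. For fixed $0<r\leq1/2$, let $p\in\Gamma$ be the point obtained by moving from $T^{-n}z^*$ a distance $r\sqrt h$ along the longer part of $\Gamma$. By the same reasoning, $(p,n)$ is a $cr$-tube, and $d(T^np)\asymp\abs{T^np-z^*}\asymp r\eps$.

We claim that $\abs{z^*-q}/\eps\to\infty$ uniformly in $z$, for each $q\in{\cal P}$. Otherwise this ratio has a finite limit along some sequence. Put $\zeta=(t,\tau)=T^np-q$. If the limit is zero, then $\zeta$ is, up to $o(\eps)$, a chord of an unstable curve whose tangents satisfy the first part of (\ref{hyp}), so that $Q(\zeta)\geq0$. If the limit is positive, then $\abs t\leq\abs\tau$ for $r$ small, since $z^*-q$ is vertical. In both cases (\ref{cone}) holds and $\abs\zeta\asymp\eps$. Since $q$ is periodic, ($*$) shows that the images of $(q,T^np]$ are unstable curves until their length reaches a constant depending only on $q$. The length of the $j$th image is comparable to $\sqrt h\,\abs{J_{n+j}(p)}$ by bounded distortion, and it is $\OO(d(T^{n+j}p))$. The tube thus extends, with a constant independent of $h$, until it reaches a fixed size. By Lemma~\ref{exit} this contradicts $\nu_*(z)\leq\nu_h$, and the claim follows.

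In the second case we now let $p(z)$ be the point $p$ with $r=1/2$, and we call $(p,n)$ a tube of the second kind. Let $Z_h$ be the union of the open discs of center $T^np$ and radius $2d(T^np)/3$, over all such tubes. By the claim, Lemma~\ref{thin} applies, and $\mu_h(Z_h)\to0$.

All the selected tubes are $\nu_1$-tubes for some fixed $\nu_1>0$. Their lengths tend to infinity and are at most $C\abs{\log h}$. Put $\nu=c_0\nu_1/2$ and
$$
{\cal N}=\sum_{j\geq0}\Lambda^{-j}\min(\abs{\xi_j},L_h).
$$
By (\ref{noise}), we may assume that ${\cal N}$ converges in law to an integrable variable ${\cal N}_\infty$. Moreover, with probability tending to $1$ we have $\abs{\xi_j}<L_h$ for all $0\leq j\leq C\abs{\log h}$. Fix $k$. If this event occurs and $\Theta_k(z_0)>C_1{\cal N}$, with $C_1$ large and independent of $k$, then the points $z_0,z_1,\ldots$ satisfy (\ref{follow}) for one of the selected tubes $(p,n)$, with the indices shifted by $k$. That tube cannot exit, since the chain stays in $N_0$. It is therefore of the second kind. With $m=n-k$, Lemma~\ref{tube} shows that the following event ${\cal F}_m$ occurs: $z_m\in Z_h$, and the products $\Pi_j=DT(z_{m-1})\cdots DT(z_j)$ satisfy
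$$
\sqrt h\,\norm{\Pi_0}\geq c_k\,d(z_m),\qquad\sqrt h\,\norm{\Pi_j}\leq C\Lambda^{-j}d(z_m)\quad(0\leq j\leq m).
$$
Shift each event ${\cal F}_m$ in time so that it ends at $z_0$. The two inequalities show that the shifted events with indices $m$ and $m-j$ are disjoint when $j>C_k$. By stationarity,
$$
\sum_m\PP({\cal F}_m)\leq(C_k+1)\,\mu_h(Z_h)\to0.
$$
Thus $\Theta_k(z_0)\leq C_1{\cal N}$ with probability tending to $1$. The nonzero values of $\Theta_k$ lie between $c\Lambda^k$ and $C^k$, and hence
$$
\limsup_{h\to0}\EE\,\Theta_k(z_0)\leq\EE\left(C_1{\cal N}_\infty\,1_{\{C_1{\cal N}_\infty\geq c\Lambda^k\}}\right).
$$
The right hand side tends to zero as $k\to\infty$.
\end{proof}

We can now pass to the limit along the chain. Consider the random profiles
$$
F_j=\frac{w_{z_j}}{Vw(z_j)},\qquad F^{(k)}=\frac{w_{T^kz_0}}{Vw(z_0)}.
$$
The density of $\mu_h$ is $\OO(\abs{Vw}^2)$, and $T$ preserves area. Therefore $\EE\norm{\ang\zeta^{-3/2}\VV F^{(k)}}^2\leq C\norm w^2$, and the laws of these profiles are tight in ${\cal Y}$. For the same reason, (\ref{green}) shows that ${\cal R}_b(T^kz_0)/Vw(z_0)\to0$ in probability. We may assume that the variables $z_j$, $\xi_j$, $\kappa(z_j)$, $A_j=DT(z_j)$, $F_j$, $F^{(k)}$, and these error terms for a countable dense set of $b$, converge jointly in law. By Skorokhod's theorem we may treat the convergence as almost sure. We keep the same letters for the limits.

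The limiting sequence $(\xi_j,A_j,F_j)_{j\in{\bf Z}}$ is stationary, with $\EE\abs{\xi_j}<\infty$ and $\ang{F_j,g}=1$. Since $\mu_h({\cal G}_h)\to1$, the limits of the functions $P$ are quadratic, and $A_{k-1}\cdots A_0$ is the limit of $DT^k(z_0)$. Let $U(A)$ denote a metaplectic operator for $A$. By (\ref{step}),
\begin{equation}\label{proc}
F^{(k)}=c\,U(A_{k-1}\cdots A_0)F_0,\qquad F_{j+1}=c'\,\pi(\xi_j)^{-1}U(A_j)F_j,
\end{equation}
where $\abs c=(\rho(z_k)/\rho(z_0))^{1/2}\asymp1$ and $c'\neq0$. The second relation follows from the first with $k=1$, from (\ref{noise}), and from stationarity.

By (\ref{beta}), the coefficient $\beta_n$ of the product $A_{j+n-1}\cdots A_j$ has a bounded limit $\beta^+(j)$ as $n\to\infty$. We put
$$
X_j={\rm supp}\left(e^{-i\beta^+(j)D_t^2/2}F_j\right)\subset\real.
$$

\begin{lemma}\label{gap}
Almost surely, $X_0\neq\real$.
\end{lemma}
\begin{proof}
Let $\delta>0$, apply Lemma~\ref{holes}, and take $\psi\in C_0^\infty((-\nu/4,\nu/4))$. Fix a large $k$. For $z\in{\cal E}_h$, let $J=J_k(z)$ and $\eta=\eta_k(z)$ be as in (\ref{fact}), and put
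$$
\psi_z(t)=e^{i\eta t^2/2}\abs J^{-1/2}\psi(t/J-t(z)),\qquad\Sigma_z=\{(t,\eta t);\ \abs{t/J-t(z)}\leq\nu/4\}.
$$
Integration by parts gives $\abs{\VV\psi_z(\zeta)}\leq C\abs J^{-1/2}\ang{{\rm dist}(\zeta,\Sigma_z)}^{-10}$, with $C$ independent of $k$. In particular $\norm{\VV\psi_z}_{L^1}\leq C\abs J^{1/2}$, and the Cauchy--Schwarz inequality yields
$$
\abs{\ang{w_{T^kz},\psi_z}}^2\leq C\int|Vw(T^kz+\sqrt h\,\zeta)|^2\ang{{\rm dist}(\zeta,\Sigma_z)}^{-10}\,d\zeta.
$$
We integrate over ${\cal E}_h$, and take $z'=T^kz+\sqrt h\,\zeta$ as a new variable in place of $z$. For fixed $z'$, we split the integral of the weight in $\zeta$ into two parts.

Where ${\rm dist}(\zeta,\Sigma_z)\geq\nu\abs J/4$, this distance is at least $c_\nu(\abs\zeta+\abs J)$, and the contribution is $\OO(\Lambda^{-k})$. For the remaining $\zeta$, and small $h$, the point $z'$ lies in the disc about $T^kp(z)$ which occurs in the definition of $\Theta_k$. Hence $\abs J\leq2\Theta_k(z')$ and $\chi_0(z')=1$. The corresponding points $z\in{\cal G}_h$ are within $C_k\sqrt h$ of each other, so they have the same $J$ and $\eta$ up to $o(1)$. Their segments $\Sigma_z$ thus lie within distance $1$ of a single segment of length $\OO(\abs J)$, and the contribution is $\OO(\Theta_k(z'))$. We have shown that, before passing to the limit,
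\begin{equation}\label{schur}
\EE\left(1_{{\cal E}_h}(z_0)\,|\ang{F^{(k)},\psi_{z_0}}|^2\right)\leq C\int\Theta_k\,d\mu_h+C\Lambda^{-k}.
\end{equation}

Pass to a joint limit which includes $1_{{\cal E}_h}(z_0)$ and $t(z_0)$. This gives an event ${\cal E}$ of probability at least $1-\delta$, and a variable $t_0$. By (\ref{fact}), the operator $U(A_{k-1}\cdots A_0)$ is $e^{-i\beta_kD_t^2/2}$, followed by the unitary dilation by $J$, and then by the multiplication by $e^{i\eta t^2/2}$. It follows from (\ref{proc}), (\ref{schur}), and Lemma~\ref{holes} that
$$
\EE\left(1_{\cal E}\,|\ang{e^{-i\beta_kD_t^2/2}F_0,\psi(\cdot-t_0)}|^2\right)\to0,\qquad k\to\infty.
$$
By Fatou's lemma, applied for a countable dense set of $\psi$, the set $X_0$ misses $(t_0-\nu/4,t_0+\nu/4)$ almost surely on ${\cal E}$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

We shall finish the proof of Proposition~\ref{core} by means of Beurling's gap theorem~\cite[Section VII.A]{Ko}: {\it let $G\in L^1(\real)$ vanish on intervals $(a_n,b_n)$, where $0<a_1<b_1<a_2<\cdots\to\infty$ and $\sum(b_n-a_n)^2/a_n^2=\infty$. If $\widehat G$ vanishes on an interval, then $G=0$.}

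Let $x_j(t,\tau)=t+\beta^+(j)\tau$. The matrix $A_j$ maps the kernel of $x_j$ to that of $x_{j+1}$, so $x_{j+1}\circ A_j=r_jx_j$ for some real $r_j$. Evaluating on $(1,0)$, whose images are unstable, and using the sign of $\beta^+$ in (\ref{beta}), we get $\abs{r_j\cdots r_{j+n-1}}\geq c\Lambda^n$. The operator $e^{-i\beta^+(j+1)D_t^2/2}U(A_j)e^{i\beta^+(j)D_t^2/2}$ is the dilation by $r_j$, followed by the multiplication by an imaginary Gaussian. Hence (\ref{proc}) gives
$$
X_{j+1}=r_jX_j-x_{j+1}(\xi_j),
$$
and therefore
$$
X_0=R_n(X_{-n}-y_n),\qquad\abs{R_n}\geq c\Lambda^n,\qquad\abs{y_n}\leq C\sum_{i\geq0}\Lambda^{-i}\abs{\xi_{-n+i}}.
$$
By Lemma~\ref{gap}, for a large constant $A$ the following event has probability at least $1/2$: the last sum is at most $A$, and $X_{-n}$ misses an interval of length $1/A$ in $[-A,A]$. By stationarity this probability does not depend on $n$, so with probability at least $1/2$ the event occurs for infinitely many $n$. For such an outcome, $X_0$ misses intervals whose lengths tend to infinity and are at least a fixed multiple of their distances to the origin. After shortening them, extracting a subsequence, and possibly reflecting the line, we obtain intervals as in Beurling's theorem.

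The proofs of Lemmas~\ref{holes} and~\ref{gap} apply equally to $T^{-1}$, with $-Q$ in place of $Q$. Almost surely, $e^{-i\beta^-D_t^2/2}F_0$ therefore vanishes on an interval, where $(1-2\kappa(z_0))\beta^-\leq-1$. By (\ref{beta}), $\beta:=\beta^--\beta^+(0)\neq0$. Put
$$
G=e^{it^2/2\beta}\,e^{-i\beta^+(0)D_t^2/2}F_0\in{\cal S}'(\real).
$$
Its support is $X_0$, and $e^{-i\beta^-D_t^2/2}F_0$ is a constant multiple of $e^{it^2/2\beta}\widehat G(t/\beta)$. Thus $\widehat G$ vanishes on an interval. Beurling's theorem applies to the Schwartz function $(G*\varphi_1)\varphi_2$, whenever $\varphi_1$ and $\widehat{\varphi_2}$ are smooth with small supports about $0$. It follows that $G=0$ with probability at least $1/2$. This contradicts $\ang{F_0,g}=1$, and Proposition~\ref{core} is proved.

\section{Proof of Theorems 1.1 and 1.2}\label{S5}

We continue to assume (\ref{contra}), and use the standard semiclassical calculus~\cite{Zw}. Since $u$ is polynomially bounded, elliptic estimates and pseudolocality apply to it. By Propositions~\ref{husimi} and~\ref{core}, together with (\ref{far}) and Lemma~\ref{window}, we have for $b=g$
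\begin{equation}\label{bdry}
V^\pm v\to0\quad\hbox{in }L^2_{\rm loc}(M\setminus B,d_hz).
\end{equation}

\begin{lemma}\label{interior}
The sequence $u$ tends to zero in $L^2$, microlocally near each point $(x_0,y_0,\xi,\eta)$ over the interior of $R$ with $\xi\neq0$.
\end{lemma}
\begin{proof}
By ellipticity and symmetry, we may assume that $(\xi,\eta)=e_\theta$ with $\xi>0$. For $x_1$ near $x_0$, Green's formula on $\Omega\cap\{x<x_1\}$ and the trace inequality used in (\ref{bessel}) give
\begin{align*}
&(2\pi h)^{-1/2}\int(h\partial_xu+i(\cos\vartheta)u)(x_1,y)\,e^{-i(x_1\cos\vartheta+y\sin\vartheta)/h}\,dy\\
&\qquad=-(2\pi h)^{-1/2}\int_{\partial\Omega\cap\{x<x_1\}}v\,e^{-i\gamma\cdot e_\vartheta/h}\,ds+\OO_{L^2(d\vartheta)}(h\norm f).
\end{align*}
Consider the lines close to the one through $(x_0,y_0)$ with direction $e_\theta$. They enter $\Omega$ in $\{x<x_1\}$ and leave it in $\{x>x_1\}$. At such lines, the wave packet transform in $\vartheta$ of the boundary term is $\rho^{-1/2}V^+v$, up to a phase and an error $\OO(h^\infty)$. By (\ref{bdry}), the left hand side tends to zero microlocally there. Taking $\sin\vartheta$ as a variable and inverting the Fourier transform, we find that $(hD_x+(1-h^2D_y^2)^{1/2})u(x_1,\cdot)\to0$ microlocally near $(y_0,\eta)$, uniformly for $x_1$ near $x_0$. This operator is elliptic at the point under consideration.
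\end{proof}

For $\abs x\leq\ell$, we now extend $u$ and $f$ to $y\in\real/4{\bf Z}$, as odd functions about $y=\pm1$. Let $\chi\in C_0^\infty((-3/4,3/4);[0,1])$ be even and equal to $1$ on $[-1/2,1/2]$, and put $u^\flat=\chi(hD_y)u$. The next lemma rules out concentration on the gliding orbit.

\begin{lemma}\label{glide}
We have $h\partial_xu^\flat\to0$ in $L^2(R)$.
\end{lemma}
\begin{proof}
Put $H=(1-h^2D_y^2)^{1/2}$ and $u_\pm=(h\partial_x\pm iH)u^\flat$. The equation gives $u_\pm(x)=e^{\pm ixH/h}u_\pm(0)+o(1)$ in $L^2_y$, uniformly for $\abs x\leq\ell$. The two leading terms are almost orthogonal in $L^2(R)$, and $u_++u_-=2h\partial_xu^\flat$, so $u_\pm(x)$ is bounded. Its semiclassical measure is transported in $x$ with velocity $\pm\eta(1-\eta^2)^{-1/2}$. By Lemma~\ref{interior}, this measure is carried by $\{y=\pm1\}$ for almost every $x$. It is therefore carried by $\{y=\pm1,\ \eta=0\}$, and is independent of $x$. In particular, for each $x\in[-\ell,\ell]$,
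\begin{equation}\label{mpm}
\left(|u^\flat|^2+|h\partial_xu^\flat|^2\right)dy\rightharpoonup m_+\delta_1+m_-\delta_{-1}\quad\hbox{on }[-1,1].
\end{equation}
We must show that $m_\pm=0$.

Let $(r,\theta)$, $\abs\theta\leq\pi/2$, be polar coordinates in the right wing. Consider
$$
{\cal B}=hD_r\,r^2\,hD_r+1-r^2\quad\hbox{on }L^2((0,1)),
$$
with the Dirichlet condition at $r=1$. Let $\Pi$ be its spectral projection for $[0,\eps]$, where $\eps>0$ is small and fixed. The range of $\Pi$ has a finite orthonormal basis $e_j$, proportional to the Bessel functions $r^{-1/2}J_{\nu_j}(\lambda r)$, with eigenvalues $1-h^2\nu_j^2+h^2/4$. By Agmon's estimate, the unit vectors in this range are $\OO(h^\infty)$ on $(0,1-\eps)$. The coefficients $c_j(\theta)=\int r^{-1/2}u\,e_j\,dr$ satisfy $c_j''+\nu_j^2c_j=-\int r^{3/2}fe_j\,dr$. Hence the square root of
$$
I(\theta)=\sum_j\left(h^2\nu_j^2\abs{c_j}^2+|hc_j'|^2\right)
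$$
is independent of $\theta$, up to $\OO(h\norm f)=o(1)$. We claim that $I(\pm\pi/2)\to m_\pm$. By symmetry it is enough to treat $\theta=\pi/2$, where $r=y$ and $\partial_\theta=-r\partial_x$.

Extend functions of $y\in(0,1)$ by zero to $(-1,0)$, and then oddly to $\real/4{\bf Z}$. Extend $r=\abs y$ evenly, so that it is Lipschitz on the circle, and put $\Psi=1-\chi(hD_y)$. We first show that
\begin{equation}\label{overlap}
\norm{\Psi\Pi}=\OO(h).
\end{equation}
Schur's test shows that the commutator of $\chi(hD_y)$ with a Lipschitz function is $\OO(h)$, also after composition with $hD_y$ on one or both sides. Thus $[\Psi,{\cal B}]=\OO(h)$. If $G$ is in the range of $\Psi$, then $\chi(2hD_y)G=0$, so $\norm{\chi(2hD_y)(rG)}\leq Ch\norm G$. This gives $\norm{rG}\leq C\norm{r\,hD_yG}+Ch\norm G$, and hence $c\norm G^2\leq\ang{{\cal B}G,G}$, with $c$ independent of $\eps$. Taking $G=\Psi F$, with $F$ in the range of $\Pi$, we get $c\norm{\Psi F}\leq\norm{\Psi{\cal B}F}+Ch\norm F$. Therefore $c\norm{\Psi\Pi}\leq\eps\norm{\Psi\Pi}+Ch$, and (\ref{overlap}) follows when $\eps<c$.

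At $\theta=\pi/2$, the numbers $c_j$ and $hc_j'$ are the coefficients of $r^{-1/2}u(\ell,\cdot)$ and $-r^{1/2}h\partial_xu(\ell,\cdot)$. Up to $\OO(h^\infty)$, we may replace the weights $r^{\mp1/2}$ by Lipschitz functions vanishing for $-1\leq y\leq1/4$. By (\ref{overlap}) and (\ref{ap2}), the contribution of $\Psi u$ to these coefficients has norm $\OO(h\cdot h^{-5/6})=o(1)$. The Cauchy data of $u^\flat$ concentrate at $y=\pm1$, $\eta=0$, so the quadratic form of ${\cal B}$ tends to zero on the weighted data. Hence $\Pi$ acts on them as the identity, and $h^2\nu_j^2$ may be replaced by $1$, with errors $o(1)$. The claim follows from (\ref{mpm}).

We conclude that $m_+=m_-=\lim I(\theta)$, uniformly in $\theta$, and the same holds in the left wing. Now $\omega$ meets $\partial\Omega$, and $u$ and $h\nabla u$ tend to zero locally in $\omega$, by (\ref{contra}) and (\ref{equi}). If $\omega$ meets a flat side, then $m_+$ or $m_-$ vanishes, by pseudolocality. If it meets an arc, we choose $\eps$ so small that $\omega$ contains a neighborhood of $\{r\geq1-\eps,\ \theta_1\leq\theta\leq\theta_2\}$ for some $\theta_1<\theta_2$. Then $\int_{\theta_1}^{\theta_2}I\,d\theta\to0$. In both cases $m_\pm=0$.
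\end{proof}

We can now prove (\ref{main1}). On the cylinder $\{\abs x<\ell\}$, the sequences $h\partial_xu$ and $hu$ are bounded in $L^2$. Their images under $-h^2\Delta-1$ are $o(h)$ in the semiclassical $H^{-1}$ norm. Their semiclassical measures are therefore carried by the unit cosphere bundle, are invariant under the straight line flow, and account for all of their local mass. These measures charge only vertical directions. For $h\partial_xu$ this follows from Lemma~\ref{interior}, the invariance, and Lemma~\ref{glide}. For $hu$ it follows from $h\partial_x(hu)\to0$. Both measures vanish over $\omega$, which meets the interior of $R$. Hence there is an interval $I\subset(-\ell,\ell)$ such that
$$
h\partial_xu\to0\quad\hbox{and}\quad hu\to0\quad\hbox{in }L^2(I\times(-1,1)).
$$
Choose a smooth $\varphi(x)$ with $\varphi'=1$ outside $I$, such that $\varphi<0$ on the right wing and $\varphi>0$ on the left wing. For $X=\varphi\partial_x$ we have $X\cdot\nn\leq0$, and (\ref{rel}) gives $2\norm{h\partial_xu}^2\leq o(1)$. This contradicts (\ref{contra}), and (\ref{main1}) is proved.

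\medskip
We turn to (\ref{main2}) and (\ref{main3}). If one of them fails, there is a sequence with $h\to0$ and $\norm u=1$ for which its right hand side tends to zero. By (\ref{main1}), we have $\norm{\partial_xu}=o(h^{-1/6})$ in the case of (\ref{main2}), and $\norm{h\partial_xu}\to0$ in both cases.

Let $I\times I'$ be an open rectangle with closure in $\omega\cap\Omega$, and let $0\leq\varphi\in C_0^\infty(I)$. Choose $\psi(y)$ on $[-1,1]$ with $\psi'=1$ outside $I'$, negative above $I'$ and positive below $I'$. Then $X=\varphi\psi\partial_y$ satisfies $X\cdot\nn\leq0$, so (\ref{rel}) gives $\int\varphi\abs{h\partial_yu}^2\to0$. By (\ref{equi}),
\begin{equation}\label{strip}
\int_\Omega\varphi(x)\abs u^2\to0.
\end{equation}

We claim that there are points $x_\pm\in[-\ell,\ell]$, as close to $\pm\ell$ as we wish, such that $\norm{u(x_\pm,\cdot)}\to0$ and $u\to0$ in $L^2$ outside $\{x_-<x<x_+\}$. In the case of (\ref{main2}) we take $x_\pm=\pm\ell$, since by homogeneity (\ref{ap2}) gives
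$$
\sup_{\abs x\geq\ell}\norm{u(x,\cdot)}\leq Ch^{1/6}(\norm{\partial_xu}+\norm f)\to0.
$$
In the case of (\ref{main3}), the set $\omega$ meets both vertical sides, so (\ref{strip}) shows that $u\to0$ on strips about $x=\pm\ell$. This provides the points $x_\pm$, depending on $h$. For the rest of the wings, the field $x\partial_x$ in (\ref{rel}) gives $\int_{\partial\Omega}(\abs x-\ell)_+\abs v^2\to0$. The field $\varphi(x)y\partial_y$, with $\varphi$ supported in $\{\abs x>\ell\}$, and (\ref{equi}) then give $\int\varphi\abs u^2\to0$. The claim follows.

On $[x_-,x_+]\times[-1,1]$ we separate variables, as in~\cite{BZ2}. The sine coefficients of $u$ satisfy $-u_k''-E_ku_k=f_k$, where $E_k=\lambda^2-(k\pi/2)^2$. If $E_k\leq0$, the maximum principle gives
$$
\norm{u_k}\leq C\left(\abs{u_k(x_-)}+\abs{u_k(x_+)}+\norm{f_k}\right).
$$
If $E_k>0$, the kernel $\sin(\sqrt{E_k}\,x)/\sqrt{E_k}$ is uniformly bounded, and the solutions of the homogeneous equation have uniformly comparable norms on any two fixed intervals. Hence $\norm{u_k}\leq C(\norm{u_k}_{L^2(I_0)}+\norm{f_k})$ for any fixed interval $I_0\subset(x_-,x_+)$. By (\ref{H}) and (\ref{strip}), we can choose $I_0$ so that $u\to0$ on $I_0\times(-1,1)$. Summing the squares over $k$, we get $\norm u\to0$. This contradiction completes the proof of Theorem~\ref{T2}.

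\medskip
It remains to deduce Theorem~\ref{T1}, and here we follow~\cite{BH}. Let $\lambda$ be real with $\abs\lambda\geq2$, and let $u\in H^2\cap H^1_0$ satisfy $(-\Delta+2ia\lambda-\lambda^2)u=F$. Pairing with $u$, we get $2\abs\lambda\norm{a^{1/2}u}^2\leq\norm F\norm u$. We apply (\ref{main2}) with $f=F-2ia\lambda u$. Since $a$ is bounded, and bounded below on $\omega$, we obtain
$$
\norm u\leq C\left(\norm F+\abs\lambda\norm{a^{1/2}u}\right)\leq C\norm F+C\left(\abs\lambda\norm F\norm u\right)^{1/2}.
$$
Therefore
$$
(-\Delta+2ia\lambda-\lambda^2)^{-1}=\OO(\abs\lambda):L^2(\Omega)\to L^2(\Omega),\qquad\abs\lambda\geq2.
$$
For a bounded damping which annihilates no Dirichlet eigenfunction, this bound is equivalent to $\norm{e^{it{\cal A}}{\cal A}^{-1}}=\OO(t^{-1/2})$. This is~\cite[Proposition 2.4]{AL}, which rests on the theorem of Borichev and Tomilov~\cite{BT}. The condition on eigenfunctions holds by unique continuation. Writing $e^{it{\cal A}}{\cal A}^{-k}=(e^{it{\cal A}/k}{\cal A}^{-1})^k$, we obtain Theorem~\ref{T1}.

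\end{document}
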